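\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\GALI}{\mathrm{GALI}}

\begin{document}

\title{The Generalized Alignment Index (GALI) and the volume of chaotic motion in multi--dimensional standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a ring of $N$ standard maps with nonlinearity $K$ and coupling $|\beta|<1/2$. For every $N$ we prove that, outside a set of initial conditions whose volume tends to zero as $K\to\infty$, there are $N$ Lyapunov exponents equal to $(1+o(1))\ln K$, and GALI$_k$ with $k>N$ decays as $K^{-(2(k-N)+o(1))n}$ from the first iteration onwards. In particular, the coupled system has positive metric entropy for all large $K$.
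\end{abstract}

\section{Introduction}

Whether an orbit of a conservative system is regular or chaotic is usually decided numerically, by an indicator built from deviation vectors. A widely used one is the Generalized Alignment Index (GALI) \cite{SBA}, which extends the Smaller Alignment Index \cite{S01}. Manos, Skokos and Bountis \cite{MSB} applied it to three coupled standard maps \cite{KG} with coupling $\beta=0.1$. On selected orbits they confirmed that it decays exponentially for chaotic motion and at most algebraically for regular motion. Its laws have also been obtained for low--dimensional tori \cite{SBA2} and periodic orbits \cite{MSA}; see the review \cite{SM}. The exponential law, however, is conditional. It expresses the index through the Lyapunov exponents, and does not show that these are nonzero on a set of positive volume.

That question is hard, since elliptic islands occur at arbitrarily large nonlinearity \cite{D}. Lower bounds on the exponents were proved after adding noise, for one standard map \cite{BXY} and for coupled ones \cite{BXYa}, and also for a standard map driven by an Anosov system \cite{BC}. For a single deterministic standard map, positive metric entropy at all large $K$ was recently proved by OpenAI \cite{OAI}, and Slijep\v{c}evi\'c \cite{Sl} sharpened this to $\ln K+O(1)$. These two theorems give no information once the maps are coupled. To our knowledge, positive volume of chaotic motion has not been proved for the system of \cite{MSB} at any nonzero coupling.

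In this paper we prove it for any number of maps, any $|\beta|<1/2$ and all large $K$. We show that the chaotic orbits fill nearly all of phase space, and we find their whole Lyapunov spectrum and the decay rates of their GALIs up to $o(\ln K)$.

The plan of the proof is due to \cite{OAI}. One measures the deficit from maximal growth, shows that a long expanding stretch of orbit decouples its two ends, and shows that two expanding stretches rarely cancel. From \cite{OAI} we also take the use of Dirichlet problems for the first estimate, and of matched times, reciprocal cosines and nested covers for the second. Two further ideas are needed here. First, a cancellation may involve a subspace of any dimension, and we reduce it to a relation in which only two coordinates produce significant poles. Second, the passage to infinite time in \cite{OAI,Sl} uses the tree--like geometry of $SL(2,\RR)$, which larger symplectic groups lack. We replace it by a direct induction on scales, in the spirit of \cite{FS}. No theorem of \cite{OAI,Sl} is assumed.

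\section{Definition of GALI and its relation to the tangent map}

Let $f$ be a $2N$--dimensional symplectic map and let $v_i(n)=Df^nv_i$ be deviation vectors along an orbit. For $2\le k\le 2N$,
\[
\GALI_k(n)=\frac{|v_1(n)\wedge\dots\wedge v_k(n)|}{|v_1(n)|\cdots|v_k(n)|}.
\]
According to \cite{SBA,MSB}, for generic vectors on a regular $N$--torus the index stays of order one if $k\le N$ and falls as $n^{-2(k-N)}$ if $k>N$. On an orbit with Lyapunov exponents $\sigma_1\ge\dots\ge\sigma_{2N}$, its exponential decay rate is $\sum_{i\le k}(\sigma_1-\sigma_i)$. We need an elementary finite--time form of the latter law.

\begin{lemma}\label{gali}
Let $s_1\ge\dots\ge s_{2N}$ be the singular values of $Df^n$ at any point, and let the $v_i$ be independent and uniform on the unit sphere. There are $C,c>0$, depending only on $N$, such that for every $t\ge1$
\[
t^{-1}\le \GALI_k(n)\,\frac{s_1^k}{s_1\cdots s_k}\le t
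\]
with probability at least $1-Ct^{-c}$.
\end{lemma}

\begin{proof}
The index ignores lengths, so we may take standard Gaussian vectors. Let $g$ be the $k\times k$ matrix of their components along the first $k$ right singular vectors. The middle quantity lies between $|\det g|/\prod|v_i|$ and $\prod|v_i|/\prod|g_{1i}|$. By Gram--Schmidt, $|\det g|$ is a product of $k$ chi--distributed variables. So each bound is a product of $2k$ such variables or their reciprocals, and each factor leaves $[t^{-1/(2k)},t^{1/(2k)}]$ with probability at most $Ct^{-1/(2k)}$.
\end{proof}

\section{Dynamical study of the $2N$--dimensional standard map}

Our model is the map $f$ given by
\begin{equation}\label{map}
\begin{aligned}
x_a'&=x_a+y_a',\\
y_a'&=y_a+\frac K{2\pi}\sin 2\pi x_a-\frac{\beta}{2\pi}\bigl\{\sin2\pi(x_{a+1}-x_a)+\sin2\pi(x_{a-1}-x_a)\bigr\},
\end{aligned}
\end{equation}
with $a$ taken modulo $N$ and all variables modulo 1. The map of \cite{MSB} is the case $N=3$.

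\begin{theorem}\label{main}
Let $N\ge1$, $|\beta|<1/2$ and $0<\varepsilon<1$. There is $K_0$ such that, for every $K\ge K_0$, the following holds for all initial conditions in a set of volume at least $1-\varepsilon$.
\begin{enumerate}
\item[(i)] For every $n\ge1$, the $N$ largest singular values of $Df^n$ lie between $K^{(1-\varepsilon)n}$ and $K^{(1+\varepsilon)n}$. The Lyapunov exponents exist, and $|\sigma_i-\ln K|\le\varepsilon\ln K$ for $1\le i\le N$.
\item[(ii)] With probability at least $1-\varepsilon$ over independent uniform initial deviation vectors,
\[
K^{-\varepsilon n}\le K^{2\max(k-N,0)\,n}\,\GALI_k(n)\le K^{\varepsilon n}
\qquad\text{for all } n\ge1,\ 2\le k\le2N .
\]
\end{enumerate}
Moreover, the metric entropy of $f$ with respect to volume is $(N+o(1))\ln K$ as $K\to\infty$.
\end{theorem}

Throughout the proof $K$ is large. Constants $C,c>0$, and those implied by $O(\cdot)$, may depend on $N$, $\beta$ and previously fixed constants, but never on $K$, the orbit or the times. The symbol $o(1)$ refers to $K\to\infty$. We write $\PP$ and $\EE$ for normalized volume and its mean, and we fix
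\[
M=K+5,\qquad \delta=10^{-3}/N,\qquad \lambda=1-4\delta .
\]

\subsection{The tangent map}

Let $q_i\in\RR^N$ be $2\pi$ times the position at time $i$. Then (\ref{map}) becomes a recurrence $q_{i+1}+q_{i-1}=\Phi(q_i)$. We use $z=(q_0,q_{-1})$ as coordinates, which is a fixed linear change. The sequence $(q_i)$ modulo $2\pi$ is stationary, and its law is invariant under the time reversal $q_i\mapsto q_{-1-i}$. Deviations obey
\begin{equation}\label{lin}
u_{i+1}+u_{i-1}=V_iu_i,\qquad V_i=V(q_i),\qquad V(q)=K\,\mathrm{diag}(\cos q^a)+B(q),
\end{equation}
where $B$ is symmetric, $\|B\|\le4$, and
\begin{equation}\label{pos}
w^TBw=2|w|^2+\beta\sum_a\cos(q^{a+1}-q^a)(w_{a+1}-w_a)^2\ge(2-4|\beta|)|w|^2 .
\end{equation}
The difference $\xi_i$ of two orbits obeys (\ref{lin}) with an extra term $\mathcal R_i(\xi_i)$ on the right. Here $\mathcal R_i(0)=0$ and $\|D\mathcal R_i(\xi)\|\le CM|\xi|$ for complex $|\xi|\le2$.

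Let $T_{a,b}$ carry $(u_a,u_{a-1})$ to $(u_b,u_{b-1})$. It is symplectic and has norm at most $M^{|b-a|}$. Its \emph{contracted space} is the span of the right singular vectors of its $N$ smallest singular values. This space is Lagrangian when $s_N>1$. The \emph{deficit} of a time interval $J=[a,b]$, of length $|J|=b-a$, is
\[
D(J)=D(a,b)=N(b-a)-\log_M\|\wedge^NT_{a,b}\| .
\]
Since $\|\wedge^NT\|=s_1\cdots s_N$ is submultiplicative, for $a\le c\le b$ we have
\[
0\le D(J)\le N|J|,\qquad D(a,b)\ge D(a,c)+D(c,b),\qquad s_N(T_{a,b})\ge M^{b-a-D(a,b)} .
\]
Lengthening $J$ by one step increases $D(J)$ by at most $2N$.

A time $c\in J$ is \emph{good for} $J$ if $D(J')\le\delta|J'|$ for every interval $J'\subset J$ having $c$ as an endpoint. As in Pliss' lemma \cite{Pl},
\begin{equation}\label{pliss}
\#\{c\in J\text{ not good for }J\}\le 2D(J)/\delta .
\end{equation}
Indeed, take the first time at which a violating interval starts, jump to the end of that interval, and repeat. The chosen intervals do not overlap, so their total length is at most $D(J)/\delta$. Right endpoints are counted in the same way.

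\begin{lemma}\label{linear}
Let $T_j=T_{c,c+j}$ have contracted space $S_j$, and let $1\le j\le m$.
\begin{enumerate}
\item[(a)] Suppose $D(c,c+i)\le\delta'i+\Delta$ for all $0\le i\le m$, where $0\le\delta'\le\delta$. Then $\mathrm{dist}(S_j,S_m)\le2M^{2\Delta-(2-3\delta')j}$, and $|T_jw|\le3M^{2\Delta-(1-3\delta')j}|w|$ for $w\in S_m$.
\item[(b)] Suppose $c$ is good for $[c,c+m]$ and $|T_mw|\le2M^{-(1-\delta)m}|w|$, as is the case for $w\in S_m$. Then $|T_jw|\le\frac12M^{-\lambda j}|w|$.
\item[(c)] If $c$ is good for $[a,b]$, then $D(a,b)\le D(a,c)+D(c,b)+\log_M2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Distance means the norm of the difference of the orthogonal projections. A unit vector $w\in S_i$ has $|T_{i+1}w|\le M^{1+\Delta-(1-\delta')i}$. Dividing by $s_N(T_{i+1})$ shows that its component orthogonal to $S_{i+1}$ is at most $M^{2\Delta-(2-3\delta')i}$. Summing over $i\ge j$ gives the first bound. Splitting $w\in S_m$ along $S_j\oplus S_j^\perp$ gives the second.

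(b) The component of $w$ orthogonal to $S_m$ is at most $2M^{-2(1-\delta)m}|w|$. With (a), this gives $|T_jw|\le5M^{-(1-3\delta)j}|w|$.

(c) Let $a<c<b$, and let $S^+,S^-$ be the contracted spaces of $T_{c,b},T_{c,a}$. Let $\mathrm{vol}(S^-,S^+)$ be the absolute determinant of the orthogonal projection $S^-\to(S^+)^\perp$. The map $T_{a,c}$ sends its most expanded $N$--plane onto $S^-$. Following this plane up to time $b$ gives, for good and other $c$ alike,
\begin{equation}\label{vol}
D(a,b)\le D(a,c)+D(c,b)-\log_M\mathrm{vol}(S^-,S^+).
\end{equation}
If $c$ is good, (b) with $j=1$ shows that $S^+$ is $O(M^{-\lambda})$--close to $\{u_c=0\}$. By time reversal $S^-$ is equally close to $\{u_{c-1}=0\}$. So the volume is at least $1/2$.
\end{proof}

We shall also use the reversed form of (b). If $b$ is good for $[c,b]$, the contracted space $E$ of $T_{b,c}$ is $O(M^{-\lambda})$--close to $\{u_{b-1}=0\}$, and its vectors shrink at least by the factor $M^{-\lambda j}$ in $j$ backward steps. If $S$ is the contracted space of $T_{c,b}$, then $T_{c,b}S^\perp=E$ and $T_{c,b}S=E^\perp$.

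\subsection{Decoupling by an expanding stretch}

Given $n\ge1$, call two orbits \emph{close near $a$} if their deficits differ by at most $1/2$ on every subinterval of $[a-3n,a+3n]$.

\begin{proposition}\label{bridge}
Let $\ell=b-a\ge100n$, and let $\mathcal A,\mathcal B,\mathcal A^*,\mathcal B^*$ be Borel sets. Suppose $\mathcal A^*$ contains every orbit that is close near $a$ to an orbit of $\mathcal A$, and $\mathcal B^*$ contains every orbit that is close near $b$ to an orbit of $\mathcal B$. Then
\[
\PP\bigl(\mathcal A\cap\mathcal B\cap\{D(a,b)\le\delta\ell/100\}\bigr)\le C\,\PP(\mathcal A^*)\,\PP(\mathcal B^*).
\]
\end{proposition}

\begin{proof}
Choose times $a',c,b'$ in the first, central and last tenths of $[a,b]$. By (\ref{pliss}), for each orbit in the event, at least $1/8$ of these triples consist of good times. It therefore suffices to bound the part of the event where one fixed triple is good. Shift time so that $c=1$, put $m=b'$, and use the coordinates $(x,y)=(q_1,q_0)\in[0,2\pi)^{2N}$.

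Consider a solution of (\ref{lin}) with $u_m=0$. Its final vector $T_{1,m}w$ has a larger component in $E^\perp$ than in $E$, so $w$ satisfies the hypothesis of Lemma \ref{linear}(b). Hence $|u_j|\le M^{-\lambda j}|u_0|$. There is thus a matrix solution with $U_0=I$, $U_m=0$ and $\|U_j\|\le M^{-\lambda j}$. Let $P_j$ be the matrix solution with $P_0=0$, $P_1=I$, so that $\|P_j\|\le M^{j-1}$.

Let $\mathcal H$ be the block tridiagonal matrix with diagonal $V_1,\dots,V_{m-1}$ and off--diagonal blocks $-I$. Block elimination gives $\det\mathcal H=\det P_m$. Symplecticity gives $P_jU_j^T=U_jP_j^T$ and $P_{j+1}U_j^T-U_{j+1}P_j^T=I$. So $(\mathcal H^{-1})_{ij}$ equals $U_iP_j^T$ for $j\le i$ and $P_iU_j^T$ for $i\le j$. In both cases
\begin{equation}\label{green}
\|(\mathcal H^{-1})_{ij}\|\le M^{j-1-\lambda i}.
\end{equation}

An orbit difference with $\xi_m=0$ and given $\xi_0$ is a solution of $\xi=U\xi_0-\mathcal H^{-1}\mathcal R(\xi)$. Use the norm $|\xi|_*=\max_iM^{\lambda i}|\xi_i|$. By (\ref{green}), on any ball of fixed radius the last term has Lipschitz constant at most $C\sum_{j\ge1}M^{(1-2\lambda)j}=o(1)$. For bounded $\xi_0$ there is therefore a unique solution in any large fixed ball, and
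\begin{equation}\label{leaf}
|\xi_i|\le2M^{-\lambda i}|\xi_0| .
\end{equation}
After time $m$ the difference grows by at most a factor $M$ per step. On $[b-3n,b+3n]$ it is thus at most $CM^{-0.35\lambda\ell+0.13\ell}\le M^{-20n}$. Marking the new orbit by hats, we get $\hat TT^{-1}=I+O(nM^{-8n})$ on every subinterval of this window. So the two orbits are close near $b$. Furthermore, the $(i,j)$ block of $\mathcal H^{-1}(\hat{\mathcal H}-\mathcal H)$, multiplied by $M^{(i-j)/2}$, is $O(M^{-(\lambda-1/2)(i+j)})$. These bounds sum to $o(1)$, whence $\det\hat P_m/\det P_m=1+o(1)$.

Now fix $(x_0,y_0)\in[0,2\pi)^{2N}$. With $\xi_0=y_0-y$, the construction takes $(x,y)$ to a point $(\hat x,y_0)\in\mathcal B^*$. Its time reverse takes $(x,y)$ to a point $(x_0,\hat y)\in\mathcal A^*$. Put $\Theta(x,y)=(\hat x,\hat y)$. This map is continuous and has bounded image. By the implicit function theorem it agrees locally with a smooth map, for which $\hat P_m\,d\hat x=P_m(dx-U_1dy)$, and similarly for $\hat y$. Its Jacobian is therefore $1+o(1)$.

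The map $\Theta$ is also injective. If two points have the same image, the difference of their forward orbits has $\xi_m=0$ and bounded $|\xi|_*$. Then (\ref{leaf}) gives $|\xi_1|\le2M^{-\lambda}|\xi_0|$. The backward orbits give $|\xi_0|\le2M^{-\lambda}|\xi_1|$, so the points coincide.

The volume to be estimated is thus at most $C$ times the product of the measures of the slice $y=y_0$ of $\mathcal B^*$ and the slice $x=x_0$ of $\mathcal A^*$. Averaging over $(x_0,y_0)$ finishes the proof.
\end{proof}

\subsection{Cancellation of two expanding stretches}

\begin{proposition}\label{cancel}
There are $\kappa_1,\gamma,C>0$ such that, for all large $K$ and all $m\ge1$,
\[
\PP\bigl(D(-m,0)\le\kappa_1m,\ \ D(0,m)\le\kappa_1m,\ \ D(-m,m)>\delta m/2\bigr)\le Ce^{-\gamma m}.
\]
\end{proposition}

We begin with the analytic fact behind this estimate. It is the counterpart of the local scarcity lemma of \cite{OAI}, and the only place where positivity in (\ref{pos}) is used. For $x=(x^+,x^-)\in\mathbb C^{2N}$, write
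\[
\mathbf V(x)=V(x^+)\oplus V(x^-)=K\,\mathrm{diag}(\cos x_l)+\mathbf B(x).
\]

\begin{lemma}\label{poles}
Along a sequence $K\to\infty$, let $x\in\RR^{2N}$, $t,\omega\in[-1,1]^{2N}$ and two labels $a\ne b$ satisfy
\begin{equation}\label{sparse}
t_a=\omega_b=1,\qquad t_b=-\omega_a=\theta,\qquad |\theta|\ge cK^{-1/2},\qquad t_l\omega_l=0\quad(l\ne a,b),
\end{equation}
and $|\cos x_l|\ge cK^{-4\delta}$ for all $l$. Let $x(h),t(h),g(h)$ be real for real $h$. Suppose that on each fixed complex disc they are holomorphic for large $K$, with
\[
x(h)=x+h\omega+O(K^{-0.99}),\quad x'''(h)=O(K^{-1.4}),\quad t(h)=t+O(K^{-0.99}),\quad g(h)=O(K^2).
\]
Put $\varphi(h)=K\,t(h)^T\mathbf V(x(h))^{-1}t(h)-g(h)$. Then the measure of $\{h\in[-16,16]:|\varphi(h)|\le K^{-1.95}\}$ tends to zero.
\end{lemma}

\begin{proof}
Suppose that along a subsequence this set has measure at least $\eta>0$. We may assume that $a,b$ are fixed and that $t$, $\omega$ and $x$ modulo $2\pi$ converge.

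The function $\varphi\det(\mathbf V/K)$ is holomorphic and $O(K^2)$ on each fixed disc $|h|\le R$, and it is $O(K^{-1.95})$ on the set. By the inequalities of Remez and Bernstein \cite{BE}, a polynomial of degree $\nu$ is bounded on $|h|\le20$ by $C(\eta)^\nu$ times its supremum on the set. Take $\nu=\lfloor c'\ln K\rfloor$, with $c'>0$ so small that $C(\eta)^\nu\le K^{0.05}$. Then fix $R$ so large that the Taylor polynomial of degree $\nu$ has error $O(K^{-2})$ on $|h|\le20$. It follows that $\varphi\det(\mathbf V/K)=O(K^{-1.9})$ on that disc.

Let $h_0,\dots,h_3\in[0,4\pi]$ be consecutive zeros of $\cos(x_b+h)$. The zeros of each $\cos(x_l+\omega_lh)$ are real and at least $\pi$ apart. So around each $h_j$ we can choose a circle, of radius comparable to any given small constant, which stays a fixed distance $\varrho>0$ from all of them. We have $|\cos w|\ge\frac2\pi\mathrm{dist}(w,\frac\pi2+\pi\mathbb Z)$ for complex $w$. Hence, at points $|h|\le20$ at distance at least $\varrho$ from its zeros,
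\[
|\cos(x_l+\omega_lh)|\ge\tfrac2\pi\max\bigl(\varrho|\omega_l|,\ |\cos x_l|-20|\omega_l|\bigr)\ge cK^{-4\delta}.
\]
The same lower bound then holds for $|\cos x_l(h)|$. On the circles, therefore, $|\det(\mathbf V/K)|\ge cK^{-0.008}$ and $\varphi=O(K^{-1.8})$.

On the circles, expand $K\mathbf V^{-1}$ to first order in $\mathbf B/K$. The remainder is $O(K^{-1.8})$, and so is every term involving a label with $t_l=0$. For a label with $\omega_l=0$, the function $1/\cos x_l(h)$ is holomorphic and $O(K^{4\delta})$ inside the circles. Consequently, on each circle
\begin{equation}\label{polar}
\sum_{l\in\{a,b\}}\frac{n_l(h)}{\cos x_l(h)}-\frac1K\sum_{l,l'\in\{a,b\}}\frac{\mathbf B_{ll'}(x(h))\,t_l(h)\,t_{l'}(h)}{\cos x_l(h)\cos x_{l'}(h)}
\end{equation}
differs by $O(K^{-1.8})$ from a function holomorphic inside. Here $n_l(h)=t_l(h)\bigl(t_l(h)+O(K^{-0.99})\bigr)=t_l^2(1+o(1))$ is holomorphic. After passing to a subsequence, one of two cases holds.

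\emph{Some $h_j$ stays away from the zeros of $\cos(x_a-\theta h)$.} Integrate (\ref{polar}) over a small circle around $h_j$. The first sum contributes $\pm2\pi i\,\theta^2(1+o(1))$, and the second contributes $O(|\theta|K^{-0.99})=o(\theta^2)$. Since $\theta^2\ge c/K$, the total cannot be $O(K^{-1.8})$.

\emph{All four $h_j$ approach zeros of $\cos(x_a-\theta h)$.} These zeros have spacing $\pi/|\theta|\ge\pi$. So $|\theta|\to1$, and the four zeros are consecutive. Let $h_j^a,h_j^b$ be the simple real zeros of $\cos x_a(h),\cos x_b(h)$ near $h_j$. Multiply (\ref{polar}) by $h-h_j^b$ and integrate. In the second sum we may pass to the limit on the circle. The result is
\[
\pm(-1)^j(1+o(1))\,(h_j^a-h_j^b)=K^{-1}\bigl(w_j^T\mathbf B(x+h_j\omega)w_j+o(1)\bigr).
\]
The sign $\pm$ is independent of $j$, and $w_j$ has entries of modulus one at $a,b$ and zero elsewhere. By (\ref{pos}), the four numbers $h_j^a-h_j^b$ alternate in sign and have modulus at least $c/K$. Their third difference therefore has modulus at least $8c/K$.

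But $h_j^a$ and $h_j^b$ are the values of the inverse functions of $x_a(h)$ and $x_b(h)$ at equally spaced points. These inverses have third derivatives $(3x_l''^2-x_l'x_l''')/x_l'^5=O(K^{-1.4})$. So the third difference is $O(K^{-1.4})$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cancel}]
We attach to each orbit in the event a list of at least $cm$ pairs of times, and show that each pair reduces the available volume by a small factor. Put $\Delta=\kappa_1m$. We may assume that $m$ exceeds a large constant.

\medskip\noindent\emph{Step 1: the cancelling subspace.}
Describe the two sides of the orbit by $q_j^+=q_j$ and $q_j^-=q_{-1-j}$, and likewise for $u$. For $v=(u_0,u_{-1})$ put $T_j^\pm v=(u_j^\pm,u_{j-1}^\pm)$, and let $S^\pm$ be the contracted space of $T^\pm_m$. On either side, ``good'' means good for that side's interval $[0,m]$. We omit the sign when treating one side. By Lemma \ref{linear}(a),
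\begin{equation}\label{decay}
M^{-j}|w|\le|T_jw|\le3M^{2\Delta-j}|w|\qquad(w\in S,\ 0\le j\le m).
\end{equation}

Any two Lagrangian spaces have a common Lagrangian complement. By compactness, there is a fixed finite family of orthogonal symplectic coordinate systems $v=(v',v'')$, in one of which
\[
S^\pm=\{v'=-G^\pm v''\},\qquad G^\pm\text{ symmetric},\qquad\|G^\pm\|\le C .
\]
Put $W=G^+-G^-$. Then $\mathrm{vol}(S^-,S^+)\ge c|\det W|$, so (\ref{vol}) gives $|\det W|\le CM^{2\Delta-\delta m/2}$. For small $\kappa_1$, some eigenvalue of $W$ therefore has modulus at most $M^{-\delta m/(4N)}$.

Consider the values $\rho=(\delta/6)^i\,\delta m/(24N)$, $0\le i\le N$. The $N+1$ intervals $(M^{-6\rho},M^{-\delta\rho})$ are disjoint. So for one such $\rho$ and some $d\ge1$,
\begin{equation}\label{gap}
W\text{ has $d$ eigenvalues of modulus}\le M^{-6\rho}\text{ and $N-d$ of modulus}\ge M^{-\delta\rho}.
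\end{equation}
Let $Z$ be the span of the eigenvectors of the first group. We now fix $\kappa_1$ so small that $\Delta\le\delta\rho/100$ for all these $\rho$. By (\ref{pliss}), each side has at most $\rho/50$ times that are not good.

\medskip\noindent\emph{Step 2: formulas at a good time.}
Let $r\in[\rho/2,3\rho]$ be good, and write $u_j=P_jv'+\tilde P_jv''$. Split $v=v_1+v_2$ along $S_r\oplus S_r^\perp$. Lemma \ref{linear}(a) gives $|T_iv_1|\le3M^{2\Delta}|v|$. The reversed form of (b) gives
\[
|T_rv_2|\le2\bigl(|u_r|+M^{\Delta-r}|v|\bigr),\qquad |T_iv_2|\le M^{-\lambda(r-i)}|T_rv_2| .
\]
Thus
\begin{equation}\label{back}
|u_i|\le C\bigl(M^{-\lambda(r-i)}|u_r|+M^{2\Delta}|v|\bigr)\qquad(0\le i\le r).
\end{equation}
If $v''=0$, then $|v_2|\ge c|v|$, because $S_r$ is close to $S$. In that case $|T_rv_2|\ge cM^{r-\Delta}|v|$, and we conclude that
\begin{equation}\label{P}
\|P_r^{-1}\|\le CM^{\Delta-r},\qquad\|P_iP_r^{-1}\|\le CM^{-\lambda(r-i)} .
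\end{equation}
Put $G_r=P_r^{-1}\tilde P_r$. Since $T_r^+$ preserves the symplectic form and $T_r^-$ reverses its sign, $G_r$ is symmetric, and on the side $\pm$
\begin{equation}\label{wr}
u_r=P_r(v'+G_rv''),\qquad u_{r-1}=P_{r-1}P_r^{-1}u_r\pm P_r^{-T}v'' .
\end{equation}

For $v\in S$ we have $|T_mv|\le M^{\Delta-(m-r)}|T_rv|$, so Lemma \ref{linear}(b) applies at time $r$:
\begin{equation}\label{forw}
|T_{r+j}v|\le\tfrac12M^{-\lambda j}|T_rv|\qquad(v\in S,\ 1\le j\le m-r).
\end{equation}
Hence $u_{r-1}$ parametrizes $S$, and $u_r=U_1u_{r-1}$, $u_{r+1}=U_2u_{r-1}$ with $\|U_j\|\le M^{-\lambda j}$. From $V_rU_1=I+U_2$ we get $\|V_r^{-1}\|\le2M^{-\lambda}$ and $U_1=V_r^{-1}+O(M^{-3\lambda})$. Inserting $v'=-Gv''$ and $u_r=U_1u_{r-1}$ in (\ref{wr}) yields
\[
G_r-G=\pm P_r^{-1}\bigl(V_r^{-1}+O(M^{-3\lambda})\bigr)P_r^{-T}.
\]
For good times $r_+,r_-$ on the two sides, write $P_\pm=P^\pm_{r_\pm}$ and $\widetilde W=G^+_{r_+}-G^-_{r_-}$. Then
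\begin{equation}\label{key}
\widetilde W-W=\sum_\pm P_\pm^{-1}\bigl(V(q^\pm_{r_\pm})^{-1}+O(K^{-2.98})\bigr)P_\pm^{-T}.
\end{equation}

\medskip\noindent\emph{Step 3: matched times.}
For $\tau\in Z$ let $w^\pm=(-G^\pm\tau,\tau)\in S^\pm$, and put
\[
\mu(j,l)=\log_M\max_{0\ne\tau\in Z}\frac{|T_j^+w^+|}{|T_l^-w^-|}.
\]
By (\ref{decay}), $|\mu(j,l)-(l-j)|\le2\Delta+1$. One step in $l$ changes $\mu$ by at most 1. So each $j\in[\rho,2\rho]$ has a partner $l$ with $|\mu(j,l)|\le1/2$, and then $|l-j|\le3\Delta$.

By (\ref{forw}), $\mu$ decreases at rate at least $\lambda$ along good $j$, and increases along good $l$. In particular each $l$ is the partner of at most two good $j$. Thus at least $\rho/2$ good $j$ have good partners. Keep every twelfth one. Successive partners then increase by at least $12\lambda-1>10$. We obtain a list of at least $\rho/24$ matched pairs $(r_+,r_-)$ of good times, with both entries increasing by at least 10 from one pair to the next.

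For a matched pair, consider the $d$--dimensional space
\[
Z'=\{(P_+^{-T}\tau,\,-P_-^{-T}\tau):\tau\in Z\}\subset\RR^{2N}.
\]
By (\ref{P})--(\ref{forw}), $|T^\pm_{r_\pm}w^\pm|=(1+o(1))|P_\pm^{-T}\tau|$. So the maximum of $|t^+|/|t^-|$ over nonzero $(t^+,t^-)\in Z'$ lies in $[\frac12M^{-1/2},2M^{1/2}]$.

Choose a set $\mathcal I$ of $d$ coordinates for which the minor of a basis of $Z'$ has maximal modulus. By Cramer's rule, $Z'$ has a basis $e_a+\sum_{b\notin\mathcal I}A_{ba}e_b$, $a\in\mathcal I$, with $|A_{ba}|\le1$. Let $\theta=A_{ba}$ be an entry of largest modulus. If $\mathcal I$ lies in the minus block, the above maximum is at most $C|\theta|$. Otherwise one basis vector shows that it is at least $1/(C|\theta|)$. In both cases $|\theta|\ge cK^{-1/2}$. Therefore the vectors
\begin{equation}\label{tw}
t=e_a+\sum_{l\notin\mathcal I}A_{la}e_l\in Z',\qquad \omega=e_b-\sum_{l\in\mathcal I}A_{bl}e_l\in Z'^\perp
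\end{equation}
satisfy (\ref{sparse}).

Let $F$ be the set of all $z$ in the event that admit a given coordinate system, given $\rho$ and $d$, and a given list of matched pairs. For each $\rho$ there are at most $C2^{6\rho}$ such sets. It remains to show that each has outer measure at most $C2^{-7\rho}$.

\medskip\noindent\emph{Step 4: nearby orbits.}
Fix a pair of the list. At any point $z$ define a norm on $\mathbb C^{2N}$ by
\[
\|v\|_z=\max_\pm\ \max_{0\le i\le r_\pm}M^{\lambda(r_\pm-i)}|u_i^\pm| .
\]
On one side, let $\xi$ be the difference of the orbits of $z+\zeta$ and $z$, and let $u$ be the solution of (\ref{lin}) with initial data $\zeta$. Variation of constants gives $\xi_i=u_i+\sum_{0\le j<i}Y_{ij}\mathcal R_j(\xi_j)$, with $\|Y_{ij}\|\le M^{i-j-1}$. Put $\alpha_i=M^{-\lambda(r-i)}\|\zeta\|_z$. If $|\xi_j|\le2\alpha_j\le2$ for $j<i$, the sum is at most $C\alpha_i^2\sum_{l\ge1}M^{(1-2\lambda)l}$. By induction on $i$,
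\begin{equation}\label{nonlin}
|\xi_i-u_i|\le CM^{-0.99}\alpha_i^2\qquad\text{whenever }\alpha_i\le M^{1/2}.
\end{equation}
Cauchy's estimate then gives
\begin{equation}\label{norms}
\|v\|_{z+\zeta}=(1+o(1))\|v\|_z\qquad(\|\zeta\|_z\le4).
\end{equation}

Now let $z\in F$. For $-1\le j<r$, replace $V_i$ by its value $\hat V_i$ on the orbit of $z+\zeta$ for $0\le i\le j$ only, and mark the resulting quantities by $(j)$. Suppose $\|\zeta\|_z\le M^{0.98(r-j)}$. Then $\|\hat V_i-V_i\|\le CM\alpha_i$ for $i\le j$. Variation of constants, (\ref{P}) and induction on $i$ give
\[
\|(P_i^{(j)}-P_i)P_r^{-1}\|\le CM^{-(r-i)}\|\zeta\|_z\sum_{l\le j}M^{(1-2\lambda)(r-l)} .
\]
In particular,
\begin{equation}\label{dist}
P_r^{(j)}=\bigl(I+O(\|\zeta\|_zM^{-0.99(r-j)})\bigr)P_r .
\end{equation}
Let $X^{(j)}$ be the matrix solution with $(v',v'')=(-G_r^{(j)},I)$. By (\ref{wr}) it vanishes at $r$ and equals $\pm(P_r^{(j)})^{-T}$ at $r-1$. Solving backwards, both $X_j^{(j)}$ and $X_j^{(j-1)}$ have the form $O(M^{r-j-1})P_r^{-T}$. The Wronskian of these two solutions vanishes at $r$ and changes only at the site $j$. Hence
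\[
G_r^{(j)}-G_r^{(j-1)}=\pm(X_j^{(j)})^T(\hat V_j-V_j)X_j^{(j-1)}=P_r^{-1}\Psi_j(\zeta)P_r^{-T}.
\]
Here $\Psi_j$ is holomorphic and bounded by $M^{2(r-j)}$ on the ball of radius $M^{0.98(r-j)}$, and $\Psi_j(0)=0$. Apply Cauchy's estimates to each $\Psi_j$ and sum over $0\le j<r$. On every ball of fixed radius we obtain
\begin{equation}\label{taylor}
G_r(z+\zeta)-G_r(z)=P_r^{-1}\bigl(\Psi^{[1]}+\Psi^{[2]}+\Psi^{[3]}\bigr)P_r^{-T},
\end{equation}
where $\Psi^{[1]}=O(M^{1.02r})$ is linear in $\zeta$, $\Psi^{[2]}=O(M^{0.04r})$ is quadratic, and $\Psi^{[3]}=O(1)$ is holomorphic.

\medskip\noindent\emph{Step 5: a scalar relation.}
Write $r=r_+$, so that $\|P_\pm^{-1}\|\le M^{5\Delta-r}$. Let $z,z+\zeta\in F$ with $\|\zeta\|_z\le3$. By (\ref{key}) and (\ref{taylor}),
\[
W(z+\zeta)=W(z)+\mathcal L(\zeta)+O(M^{-1.95r}),
\]
where $\mathcal L$ is linear and $O(M^{-0.97r})$. Use blocks with respect to $Z\oplus Z^\perp$, with $Z$ taken at $z$. By (\ref{gap}), $W(z+\zeta)$ is within $M^{-3r}$ of a matrix of rank $N-d$. The $22$ block of that matrix is invertible, with inverse $O(M^{\delta\rho})$, so its Schur complement vanishes. This gives
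\begin{equation}\label{schur}
W(z+\zeta)_{11}=\mathcal L(\zeta)_{12}\,W(z)_{22}^{-1}\,\mathcal L(\zeta)_{21}+O(M^{-2.9r}),
\end{equation}
where the first term is absent if $d=N$.

Let $\tau\in Z$ correspond to the vector $t$ of (\ref{tw}) at $z$, so that $|\tau|\le CM^r$. With $\tau$ fixed, define the holomorphic functions
\[
t(\zeta)=\bigl(P_+(z+\zeta)^{-T}\tau,\,-P_-(z+\zeta)^{-T}\tau\bigr),\qquad x(\zeta)=(q^+_{r_+},q^-_{r_-})(z+\zeta).
\]
By (\ref{dist}), $t(\zeta)=t+O(K^{-0.99})$ on fixed balls. Evaluate the quadratic forms in (\ref{key}), taken at $z+\zeta$, on $\tau$. Using (\ref{taylor}) and (\ref{schur}), we find
\begin{equation}\label{scalar}
t(\zeta)^T\mathbf V(x(\zeta))^{-1}t(\zeta)=p(\zeta)+g_0(\zeta)+O(K^{-2.98})\qquad(z+\zeta\in F,\ \|\zeta\|_z\le3).
\end{equation}
Here $p$ is a real polynomial of degree at most two. The function $g_0$ is real for real $\zeta$, and is holomorphic and $O(1)$ on fixed balls.

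We also need a direction that moves $x$ along $\omega=(\omega^+,\omega^-)$. Since $\omega\perp Z'$, the vector $P_+^{-1}\omega^+-P_-^{-1}\omega^-$ lies in $Z^\perp$. It therefore equals $Wv''$ for some $v''\in Z^\perp$. Put $v'=P_+^{-1}\omega^+-G^+_{r_+}v''$. By (\ref{gap}),
\[
M^{2\Delta}|v|\le CM^{\delta\rho+7\Delta-r}\le M^{-\lambda r_\pm}.
\]
By (\ref{wr}) and (\ref{key}), $u^+_{r_+}=\omega^+$ and $u^-_{r_-}=\omega^--P_-(\widetilde W-W)v''=\omega^-+O(M^{-r})$. So (\ref{back}) gives $1/2\le\|v\|_z\le C$.

\medskip\noindent\emph{Step 6: volume.}
Let $\hat F_z$ be the real $M^{-9}$--neighborhood, in the norm $\|\cdot\|_z$, of $\{\zeta:\|\zeta\|_z\le3,\ z+\zeta\in F\}$. We claim that, uniformly in all the data,
\begin{equation}\label{local}
\text{volume of }\hat F_z=o(1)\times\text{volume of }\{\|\zeta\|_z<1\}.
\end{equation}
Let $\|p\|$ be the maximum of $|p|$ on the real ball of radius 4.

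If $\|p\|\ge K$, then (\ref{scalar}) gives $|p|\le C\|p\|/K$ on $\hat F_z$. For a polynomial of degree at most two on a convex body, the set where $|p|\le\eta\max|p|$ has relative volume at most $C\eta^{1/2}$, with $C$ depending only on the dimension \cite{BG}. This proves (\ref{local}) in that case.

If $\|p\|<K$, then $p+g_0=O(K)$ on fixed complex balls. So (\ref{scalar}) and the bound $\|\mathbf V^{-1}\|\le CM^{-\lambda}$ persist on $\hat F_z$. The latter implies $|\cos x_l|\ge cK^{-4\delta}$. On a line $\zeta_1+hv$ with $\zeta_1\in\hat F_z$, the points of $\hat F_z$ have $|h|\le16$. Lemma \ref{poles} applies on this line with $g=K(p+g_0)$. Its hypotheses on $x(h)$ follow from (\ref{nonlin}); for $x'''$ we use Cauchy's estimate on a disc of radius $cM^{1/2}$. As the lemma holds for every sequence of data, these lines meet $\hat F_z$ in sets of $h$--measure uniformly $o(1)$. Since $\|v\|_z\le C$, Fubini's theorem gives (\ref{local}).

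Finally, let $\Omega_i$ be the union over $z\in F$ of the open unit balls about $z$ in the norms of the $i$th pair. These balls are small enough to embed in the torus. Choose a maximal disjoint subfamily; it is finite, since their volumes are bounded below. By (\ref{norms}), every $z\in F$ satisfies $\|z-z_*\|_{z_*}\le3$ for some chosen center $z_*$. The norm of the next pair is at least $M^{10\lambda}$ times the present one. So $\Omega_{i+1}$ is covered by the sets $z_*+\hat F_{z_*}$, and (\ref{local}) gives $\PP(\Omega_{i+1})\le2^{-168}\PP(\Omega_i)$ for large $K$. There are at least $\rho/24$ pairs, and $F\subset\Omega_i$ for each of them. Hence $F$ has outer measure at most $C2^{-7\rho}$. Since $\rho\ge cm$, the proposition follows.
\end{proof}

\subsection{From short to arbitrarily long times}

\begin{proposition}\label{mean}
$\sup_{m\ge1}\EE D(0,m)/m\to0$ as $K\to\infty$.
\end{proposition}

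The idea is that a new loss of growth at a large scale has three possible sources. Two separate losses are rare by Proposition \ref{bridge}. One short loss stays confined by Proposition \ref{cancel}. Long trapping episodes cannot be excluded, but their contributions telescope over the scales.

Put $\kappa=\min(\kappa_1/3,\,10^{-4}\delta)$. At a scale $n\ge4N/\kappa$, attach to each index $i\in\mathbb Z$ the window $I_i=[(i-3)n,(i+3)n]$ and the numbers
\[
H_i=\max_{J\subset I_i,\ |J|\ge n}\frac{D(J)+1}{|J|},\qquad\psi_i=\max(H_i-\kappa,0)\le N+1 .
\]
We use the following terms.
\begin{itemize}
\item The index $i$ is \emph{clean} if $\psi_i\le\kappa$, and \emph{dirty} otherwise. A \emph{run} is a set of 100 consecutive clean indices.
\item It is \emph{fast} if $I_i$ contains an interval $J$ of length $n$ with $D(J)\le2\kappa n+\frac12$, and \emph{nearly fast} if this holds with $1$ in place of $\frac12$. A clean index and its two neighbors are fast.
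\item It is \emph{trapped} if $[i-200,i+200]$ contains no run.
\end{itemize}
The quantities we follow from scale to scale are
\[
\chi=\EE\bigl[\psi_0^2\,;\ 0\text{ nearly fast}\bigr],\qquad y=\PP(0\text{ trapped}),\qquad p=\PP(H_0>\kappa/2).
\]
The next lemma is a form of the avalanche principle \cite{GS}.

\begin{lemma}\label{glue}
Let $|J|\ge n$, and suppose that all indices $i$ with $in\in J$ are clean. With the maximum and the sum taken over these indices,
\[
D(J)+1\le\kappa|J|+\min\Bigl(|J|\max\psi_i,\ 6n\sum\psi_i\Bigr)\le2\kappa|J| .
\]
\end{lemma}

\begin{proof}
We show by induction on $|J|$ that $J$ splits into pieces $J_l$, of lengths in $[n,3n]$, with $D(J)+1\le\sum(D(J_l)+1)$. This suffices, because each piece contains a point $in$ and lies in $I_i$, and each $i$ is used at most twice.

If $|J|>3n$, take a subinterval of length $3n$. Its deficit is at most $6\kappa n$, so by (\ref{pliss}) its middle third contains a time $c$ good for it. Intervals in $J$ with endpoint $c$ and length at least $n$ are controlled by the induction hypothesis. So $c$ is good for $J$. We cut there by Lemma \ref{linear}(c) and apply the hypothesis to both parts.
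\end{proof}

\begin{lemma}\label{step}
There are constants $L\in\mathbb N$, $L\ge2$, and $C_2,C_3>0$ such that, with primes denoting the scale $Ln$,
\[
\chi'\le\tfrac14\chi+C_2(y-y')+C_3(p\chi+1/n).
\]
\end{lemma}

\begin{proof}
Put $R=\lceil1000N/\kappa\rceil$, and let $L\ge R$ be a multiple of 1000, to be fixed below.

\emph{Two separate losses.} Consider the pairs $i,l\in[-300L,300L]$ such that $|i-l|\ge100$, $i$ is fast, $\psi_l>0$, and the deficit between $in$ and $ln$ is at most $\delta|i-l|n/100$. Let $Q$ be the largest $\psi_i$ over such pairs, or zero if there is none. For $t\ge2/n$, Proposition \ref{bridge} gives
\[
\PP(Q>t)\le CL^2\,p\ \PP(\psi_0>t/2,\ 0\text{ nearly fast}).
\]
Integrating against $2t\,dt$, we get
\begin{equation}\label{Q}
\kappa^2\,\PP(Q>\kappa)\le\EE Q^2\le CL^2p\chi+4/n^2 .
\end{equation}
If $Q\le\kappa$, then
\begin{equation}\label{norun}
\text{no run lies between two dirty indices of }[-300L,300L].
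\end{equation}
Indeed, the nearest dirty indices $i<l$ on the two sides of a run are fast. Lemma \ref{glue}, applied to $[in+1,ln-1]$, gives $D(in,ln)\le3\kappa(l-i)n$. This would force $Q>\kappa$.

\emph{Trapping.} Suppose $Q\le\kappa$ and $[-11L,11L]$ contains a run. By (\ref{norun}), all indices of $[11L,300L]$ or of its mirror image are clean. By Lemma \ref{glue}, the indices $14,\dots,200$ or their negatives are clean at scale $Ln$. So $0$ is not trapped at that scale.

Consequently, if $Q\le\kappa$ and $0$ is trapped at scale $Ln$, every index $|i|\le10L$ is trapped at scale $n$. Let $\mathcal T$ be the event that some $|i|\le10L$ is trapped at scale $n$ while $0$ is not trapped at scale $Ln$. For a single $i$ this has probability at most $y-y'+\PP(Q>\kappa)$. Hence
\begin{equation}\label{T}
\PP(\mathcal T)\le21L\bigl(y-y'+\PP(Q>\kappa)\bigr).
\end{equation}

\emph{Cancellation.} Let $\mathcal C$ be the union of the events of Proposition \ref{cancel}, over all $m\ge n$ and all centers $in$ with $|i|\le3L$. Then $\PP(\mathcal C)\le CL/n$.

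\emph{The remaining orbits.} Suppose that $0$ is nearly fast at scale $Ln$, that $Q\le\kappa$, and that neither $\mathcal T$ nor $\mathcal C$ occurs. Let $\psi_*$ be the largest $\psi_i$ over fast indices $|i|\le3L$. We claim that
\begin{equation}\label{claim}
\psi_0'\le Q+C_1\psi_*/L,\qquad\text{with $C_1$ independent of $L$}.
\end{equation}

First, $[-3L,3L]$ contains a run. By superadditivity, $[-3Ln,3Ln]$ contains an interval $J$ of length $1000n$ with $D(J)\le2000\kappa n+\frac12$, and $J$ contains a point $i_0n$ with $i_0$ fast. Suppose there is no run, and move from $i_0$ towards the farther end of $J$. The first dirty index, possibly $i_0$ itself, is met within 100 steps and is fast. Another dirty index lies between 100 and 200 steps further on. The deficit between them is at most $D(J)\le\delta n$. So $Q>\kappa$, a contradiction.

It follows that $0$ is not trapped at scale $Ln$. As $\mathcal T$ does not occur, no index $|i|\le10L$ is trapped at scale $n$. By (\ref{norun}), any two dirty indices of $[-10L,10L]$ are then less than 400 apart.

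Suppose all indices $|i|\le3L$ are clean, and let $\psi_*$ be attained at $i_*$. If $\psi_l>0$ for some $|l|\le3L$ with $|l-i_*|\ge100$, Lemma \ref{glue} gives $\psi_0'\le\psi_*\le Q$. Otherwise it gives $\psi_0'\le1200\psi_*/L$.

Suppose instead that some index $|i|\le3L$ is dirty. One such index has a clean neighbor and so is fast; thus $\psi_*>\kappa$. Move the origin to this index. Indices with $400\le|i|\le7L$ are now clean, so
\[
D(0,m),\ D(-m,0)\le2\kappa m+800Nn\le3\kappa m\qquad(Rn\le m\le7Ln).
\]
This has two consequences. Since $\mathcal C$ does not occur, $D(-m,m)\le\delta m/2$ for these $m$. Since $Q\le\kappa$, we have $\psi_i=0$ for $R\le|i|\le7L$. By Lemma \ref{glue}, then, $D(J)\le\kappa|J|$ for all $J\subset\pm[Rn,7Ln]$ with $|J|\ge n$.

Choose $c_+$ in the middle third of $[2Rn,(2R+3)n]$ and good for that interval. It is then good for $[Rn,7Ln]$. For $-7Ln\le c<Rn$, put $m=\max(c_+,|c|)\le2(c_+-c)$. Then $D(c,c_+)\le D(-m,m)\le\delta(c_+-c)$. So $c_+$ is good for $[-7Ln,7Ln]$. Choose $c_-$ in the same way on the left.

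Cut any interval $J$ that enters $H_0'$ at those of $c_\pm$ which it contains. Lemma \ref{linear}(c) gives $D(J)+1\le\kappa|J|+N(4R+6)n+3$. Hence $\psi_0'\le C/L\le C\psi_*/(\kappa L)$, with $C$ independent of $L$. This proves (\ref{claim}).

Since $\EE\psi_*^2\le7L\chi$, we arrive at
\[
\chi'\le(N+1)^2\bigl(\PP(Q>\kappa)+\PP(\mathcal T)+\PP(\mathcal C)\bigr)+2\,\EE Q^2+14C_1^2\chi/L .
\]
Fix $L\ge56C_1^2$ and insert (\ref{Q}) and (\ref{T}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{mean}]
Use the scales $n_j=L^jn_0$, with $n_0\ge4N/\kappa$, and write $\chi_j,y_j,p_j$ for the corresponding quantities. Let $\mathcal G_{-1}$ be the event that $D(J)\le\kappa|J|/4$ for all $J\subset[-3n_0,3n_0]$.

Each $q_i$ is uniformly distributed. So for fixed $n_0$, with probability $1-o(1)$, all $|\cos q_i^a|$ in this window exceed $1/\ln K$. For a matrix solution starting from $0,I$, the ratios $P_{i+1}P_i^{-1}=V_i-P_{i-1}P_i^{-1}$ then have all singular values above $K/(2\ln K)$, by induction. Hence $D(J)=o(1)|J|$ there. Therefore $\PP(\mathcal G_{-1}^c)$, $\EE D(0,1)$, $\chi_0$, $y_0$ and $p_0$ all tend to zero as $K\to\infty$.

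Suppose that $C_3p_j\le1/4$ for all $j\le l$. Summing Lemma \ref{step} gives
\[
\sum_{j\le l}\chi_j\le\Sigma:=2(\chi_0+C_2y_0+2C_3/n_0).
\]
For $j\ge0$, let $\mathcal G_j$ be the event that all indices $|i|\le10L$ are clean at scale $n_j$. On $\mathcal G_{j-1}$ the index $0$ is clean at scale $n_j$. If $\mathcal G_j$ then fails, the dirty index nearest to $0$ is fast. So $\PP(\mathcal G_{j-1}\setminus\mathcal G_j)\le21L\chi_j/\kappa^2$. By Lemma \ref{glue}, on $\mathcal G_{-1}\cap\dots\cap\mathcal G_l$ the time $0$ is good for $[-10n_{l+1},10n_{l+1}]$.

Let $m\le10n_{l+1}$, and cut $[0,m]$ at all its good times. A piece of length $\ell\ge2$ contains at least $\ell/2$ times that are not good, and has deficit at most $N\ell$. Lemma \ref{linear}(c) and stationarity give
\begin{equation}\label{close}
\frac{\EE D(0,m)}m\le\epsilon_*:=\EE D(0,1)+\log_M2+2N\bigl(\PP(\mathcal G_{-1}^c)+21L\Sigma/\kappa^2\bigr).
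\end{equation}
At scale $n$, the inequality $H_0>\kappa/2$ implies $D(I_0)>\kappa n/4$. So Markov's inequality gives $p_{l+1}\le24\epsilon_*/\kappa$.

The number $\epsilon_*$ does not depend on $l$. It can be made arbitrarily small by taking first $n_0$ and then $K$ large. Once $C_3p_0\le1/4$ and $24C_3\epsilon_*/\kappa\le1/4$, the induction on $l$ closes, and (\ref{close}) holds for every $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eta>0$. By the argument for (\ref{pliss}), at most $D(0,m+n_*)/\eta$ times $c\in[0,m)$ satisfy $D(c,c+n)>\eta n$ for some $n\le n_*$. Take means, divide by $m$, and let $m\to\infty$ and then $n_*\to\infty$. Proposition \ref{mean} yields
\[
\PP\bigl(D(0,n)\le\eta n\text{ for all }n\ge1\bigr)=1-o(1).
\]
On this set the $N$ largest singular values of $T_{0,n}$ lie in $[M^{(1-\eta)n},M^n]$, and the others are their reciprocals. The singular values of $Df^n$ differ from these by bounded factors. The Lyapunov exponents exist almost everywhere by Oseledets' theorem \cite{O}. This proves (i).

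On the same set,
\[
\frac{s_1\cdots s_k}{s_1^k}=K^{-2\max(k-N,0)\,n+O(\eta n)} .
\]
Apply Lemma \ref{gali} with $t=K^{\eta n}$. The failure probabilities, summed over $k$ and $n\ge1$, are $o(1)$. Taking $\eta$ small compared with $\varepsilon$ proves (ii).

Finally, for a smooth volume--preserving diffeomorphism of a compact manifold, Pesin's formula \cite{Pe} states that the metric entropy is the mean of the sum of the positive exponents. Each exponent is at most $\ln M$, so (i) gives the last assertion.
\end{proof}

\section{Conclusions}

We have proved that, for any number $N$ of coupled standard maps with $|\beta|<1/2$ and for all large $K$, chaotic orbits with no zero Lyapunov exponent occupy nearly all of phase space. On most of them the indices with $k>N$ fall as $K^{-2(k-N)n}$, to leading order in the exponent and with no initial transient. This is the law $n^{-2(k-N)}$ of regular motion with $n$ replaced by $K^n$. The proof uses only that the coupling is the gradient of a fixed trigonometric polynomial and that $B$ is positive definite. It therefore also covers other finite lattices and all--to--all coupling, up to a coupling strength independent of $K$.

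The threshold $K_0$ is not explicit, so we make no claim about the value $K=3$ used in \cite{MSB}. For $k\le N$ we have shown that the decay rate of GALI$_k$ is $o(\ln K)$, but not whether it is positive, which would require separating the positive exponents from one another. For a single map, the error term $O(1)$ of \cite{Sl} is sharper than ours. Obtaining it for coupled maps, and treating $|\beta|\ge1/2$, are left open.

\end{document}
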